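# The Fourth Moment of Dirichlet $L$-Functions with Four Twists of Full Conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with a power saving, for the average of
$$L(\chi\chi_1,\tfrac12)L(\chi\chi_2,\tfrac12)\overline{L(\chi\chi_3,\tfrac12)L(\chi\chi_4,\tfrac12)}$$
over the characters $\chi$ modulo a prime $q$. The $\chi_i$ are arbitrary characters of the same modulus $q$, subject only to $\{\chi_1,\chi_2\}\cap\{\chi_3,\chi_4\}=\emptyset$. The main tools are expansion in $\mathrm{SL}_2(\mathbb F_q)$, the Riemann hypothesis over finite fields, and an amplification argument for matrices of determinant $q$. We deduce that for every large prime $q$ and any four characters $\chi_i$ modulo $q$, many $\chi$ have all four values $L(\chi\chi_i,\frac12)$ non-zero.

**Table of contents**

1. Introduction
2. Background
3. The Twisted Fourth Moment
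4. The Off-Diagonal Term
5. A Complete Character Sum
6. Simultaneous Non-Vanishing

## 1. Introduction

Young [Y] evaluated the fourth moment of the central values $L(\chi,\frac12)$ modulo a prime $q$ with a power saving error term. Blomer, Fouvry, Kowalski, Michel and Milićević [BFKMM1, BFKMM2] improved the saving. Hough [H] and Zacharias [Z1] inserted a factor $\chi(\ell_1)\overline\chi(\ell_2)$, and Zacharias used it to mollify the moment. Gao, Wu and Zhao [GWZ] have since treated longer mollifiers and general moduli.

The motivation for [Z1] was the simultaneous non-vanishing of several values $L(\chi\chi_i,\frac12)$. This problem calls for moments in which each factor carries its own twist $\chi_i$. Zacharias [Z2] evaluated such a moment with three factors, for arbitrary $\chi_i$ modulo $q$. Bui, Florea and Milinovich [BFM1] recently reached four factors, for characters of pairwise coprime squarefree moduli at most $q^{11/4352-\varepsilon}$ (see also [BFM2, §3]).

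This paper treats four factors with twists of conductor $q$. Let $\chi_1,\dots,\chi_4$ be characters modulo $q$. We call the quadruple *admissible* if
$$\chi_i\ne\chi_j\qquad\text{for } i\in\{1,2\},\ j\in\{3,4\}.$$
Let $s_i=\frac12+it_i$ with $t_i$ real, and let $\ell_1,\ell_2$ be coprime positive integers not divisible by $q$. We define
$$\mathscr T=\frac1{q-1}\sum_{\chi\ (\mathrm{mod}\ q)}L(\chi\chi_1,s_1)L(\chi\chi_2,s_2)\overline{L(\chi\chi_3,s_3)L(\chi\chi_4,s_4)}\,\chi(\ell_1)\overline\chi(\ell_2).$$
To describe the main term, put
$$a(n)=\sum_{n_1n_2=n}\frac{\chi_1(n_1)\chi_2(n_2)}{n_1^{it_1}n_2^{it_2}},\qquad b(n)=\sum_{n_3n_4=n}\frac{\chi_3(n_3)\chi_4(n_4)}{n_3^{it_3}n_4^{it_4}},\qquad \mathscr Z(s)=\sum_{n\ge1}\frac{a(\ell_2n)\overline{b(\ell_1n)}}{n^s}.$$
The series $\mathscr Z(s)$ is the product of the four functions $L(\chi_i\overline\chi_j,s+it_i-it_j)$, $i\le2<j$, and an Euler product that converges absolutely for $\Re s>\frac12$. For an admissible quadruple it is therefore holomorphic at $s=1$.

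**Theorem 1.1.** *There are absolute constants $A,\delta>0$ such that, for every prime $q$ and every admissible quadruple modulo $q$,*
$$\mathscr T=\frac{\mathscr Z(1)}{(\ell_1\ell_2)^{1/2}}+O\big(Y^Aq^{-\delta}\big),\qquad Y=\ell_1\ell_2\big(1+\max_i|t_i|\big).$$
*The implied constant is absolute. In particular, if $\ell_1=\ell_2=1$ and all $t_i=0$, then*
$$\mathscr T=\frac{L(\chi_1\overline\chi_3,1)L(\chi_1\overline\chi_4,1)L(\chi_2\overline\chi_3,1)L(\chi_2\overline\chi_4,1)}{L(\chi_1\chi_2\overline{\chi_3\chi_4},2)}+O(q^{-\delta}).\tag{1.1}$$

The exponent $\delta$ is small, and we have not computed it. Without admissibility, one of the $L$-functions in (1.1) has a pole and the main term changes shape. We do not consider those quadruples. The case of four equal characters is the subject of [Y] and [Z1].

### 1.1. Outline of the Proof

Orthogonality and a partition of unity lead to sums
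$$\frac1{(N_1N_2N_3N_4)^{1/2}}\sum_{\substack{n_1n_2\equiv n_3n_4\ (\mathrm{mod}\ q)\\ n_i\asymp N_i}}\chi_1(n_1)\chi_2(n_2)\overline\chi_3(n_3)\overline\chi_4(n_4),$$
with smooth weights, where $N_i=q^{1/2+y_i}$ and $y\in[-\frac12,\frac12]^4$. The terms $n_1n_2=n_3n_4$ produce the main term. Hölder's inequality bounds the rest by $q^\varepsilon$, and we need to save a power of $q$ at every point $y$ of the cube.

The usual approach is through a shifted convolution problem. Here its coefficients belong to Eisenstein series whose level is as large as the length of the sum, or larger. We use four other arguments.

*Expansion* (§4.1). Suppose that $y_1+y_2>0>y_3+y_4$. Poisson summation in $n_1,n_2$ turns the sum into a matrix coefficient of a representation of $\mathrm{SL}_2(\mathbb F_q)$, which we bound by the theorem of Bourgain and Gamburd [BG]. Shkredov [S] introduced this use of expansion for bilinear forms with Kloosterman sums.

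*The trace method* (§4.2). Suppose that $y_1+y_2$ and $y_3+y_4$ are both positive. Poisson summation in all four variables gives a bilinear form with a hypergeometric kernel. We show that a high power of this kernel has bounded trace. On the other hand, a dilation symmetry turns one large singular value into many. For traces of powers of Kloosterman kernels, compare [BP].

*Amplification* (§4.3). At $y=0$ we must find cancellation over matrices of determinant about $q$. Duke, Friedlander and Iwaniec [DFI] allow oscillating coefficients in two entries, which is not enough here. The reduction of such a matrix modulo $q$ has rank one, and our summand is a function of its column times a function of its row. We remove the first factor by amplifying with the diagonal torus, in the spirit of Venkatesh [V]. The second is handled by a version of the theorem of Fouvry, Kowalski and Michel [FKM] on twisted Hecke orbits. We prove this version, since we need polynomial dependence on the level.

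*Differencing* (§4.4). Up to symmetry, the remaining points lie on the hyperplane $y_3+y_4=0$. There we apply an additive shift and the Cauchy–Schwarz inequality. The result is either a sum of Burgess type, or a sum of the original shape with a new admissible quadruple, at a point that has already been treated.

### 1.2. Application to simultaneous non-vanishing

Zacharias [Z2] proved that three values $L(\chi\chi_i,\frac12)$, with arbitrary $\chi_i$ modulo $q$, are simultaneously non-zero for a positive proportion of $\chi$. Bui, Florea and Milinovich [BFM1] obtained simultaneous non-vanishing for four twists of small conductor, with a positive proportion under the Generalized Riemann Hypothesis. Our second result allows four arbitrary twists modulo $q$.

**Theorem 1.2.** *Let $\varepsilon>0$, and let $q$ be a prime that is large in terms of $\varepsilon$. For any characters $\chi_1,\dots,\chi_4$ modulo $q$, at least $q^{1/3-\varepsilon}$ characters $\chi$ modulo $q$ satisfy*
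$$\big|L(\chi\chi_1,\tfrac12)L(\chi\chi_2,\tfrac12)L(\chi\chi_3,\tfrac12)L(\chi\chi_4,\tfrac12)\big|\ge q^{-\varepsilon}.$$

Both theorems are unconditional. We do not obtain a positive proportion, for which the usual argument needs a sharp bound on a moment of order greater than four.

### 1.3. Notations and conventions

We assume that $q$ is large. All characters are modulo $q$ and vanish on multiples of $q$, including the principal character $\chi_0$. We write $\mathbb E_\chi$ for the average over all characters, and set
$$e_q(x)=e^{2\pi ix/q},\qquad \mathfrak g(\chi)=q^{-1/2}\sum_{x\in\mathbb F_q}\chi(x)e_q(x).$$
A bar over an integer denotes its inverse modulo $q$. The norm of a sequence is its $\ell^2$-norm.

The letters $\varepsilon$, $\delta$ and $C$ denote an arbitrarily small positive number, some positive number, and a large absolute constant. They may change from one occurrence to the next. A quantity is *negligible* if it is $O_B(q^{-B})$ for all $B$. We omit negligible terms from identities.

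## 2. Background

### 2.1. Weights and Poisson Summation

A *weight* of length $N\ge1$ and complexity $Z\ge1$ is a function on $\mathbb Z$ of the form
$$u(n)=\varpi(n)W(n/N).$$
Here $|\varpi|\le1$ and $\varpi$ has a period $R\le Z$. The function $W$ is smooth, supported in $[-1,1]$, and satisfies $W^{(j)}\ll_jZ^j$. The weight is *dyadic* if $W$ is supported in $[\frac14,1]$ and $\int W=0$.

We assume that $Z\le q^{1/100}$ and, except in §3.2, that $N\le q^2$. Four weights that occur together are given a common period $R$, which at worst replaces $Z$ by $Z^4$. We put
$$D_u(\chi)=\sum_nu(n)\chi(n),\qquad U(x)=\sum_{n\equiv x\ (\mathrm{mod}\ q)}u(n),\qquad N^*=\frac{Z^2q^{1+\varepsilon}}N.$$

**Lemma 2.1.** *Suppose that $N^*<q$. There is a sequence $u^*$, supported on $0<|h|\le N^*$ and with $\|u^*\|^2\ll Z^2N$, such that for $\chi\neq\chi_0$*
$$D_u(\chi)=\mathfrak g(\chi)\chi(R)\sum_hu^*(h)\overline\chi(h).\tag{2.1}$$
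*If $u$ is dyadic, then (2.1) also holds for $\chi_0$, and*
$$U(x)=q^{-1/2}\sum_hu^*(h)e_q(\overline Rhx).\tag{2.2}$$

*Proof.* Poisson summation modulo $qR$ gives (2.2), with $h$ running over $\mathbb Z$ and
$$u^*(h)=\frac N{\sqrt q}\,\widehat W\Big(\frac{hN}{qR}\Big)\frac1R\sum_{r\ (\mathrm{mod}\ R)}\varpi(qr)e^{2\pi ihr/R}\ll_B\frac N{\sqrt q}\Big(1+\frac{|h|N}{qZ^2}\Big)^{-B}.$$
The terms $|h|>N^*$ are negligible, and $u^*(0)=0$ if $u$ is dyadic. Multiplying by $\chi(x)$ and summing over $x$ gives (2.1). ∎

By the divisor bound, forming the Dirichlet convolution of two such sequences multiplies their norms, up to a factor $q^\varepsilon$. In particular, for dyadic $u$,
$$\mathbb E_\chi|D_u(\chi)|^4\ll Z^Cq^\varepsilon N^2.\tag{2.3}$$
This follows from orthogonality, applied directly if $N\le\sqrt q$ and after (2.1) otherwise.

We shall also use the elementary bound
$$\Big|\frac1J\sum_{j=1}^Je_q(jm)\Big|\ge\frac12\qquad\text{for }|m|\le\frac q{20J}.\tag{2.4}$$
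Thus a function $f$ on $\mathbb F_q$ whose frequencies lie in this range can be written as $f(x)=J^{-1}\sum_{j\le J}\tilde f(x+j)$. The function $\tilde f$ has the same frequencies, and $\|\tilde f\|\le2\|f\|$.

### 2.2. Character Sums

We refer to [IK, Chapters 11 and 12] for the following facts. If $a_1,\dots,a_m\in\mathbb F_q$ are distinct and the $\psi_i$ are not all principal, then Weil's bound gives
$$\sum_{x\in\mathbb F_q}\prod_i\psi_i(x+a_i)\ll_m\sqrt q .$$
It implies that, for $\psi\ne\chi_0$, $J<q$ and $k\geq 1$,
$$\sum_{x\in\mathbb F_q}\Big|\frac1J\sum_{j\le J}\psi(x+j)\Big|^{2k}\ll_k qJ^{-k}+\sqrt q.\tag{2.5}$$
Let $I$ be an arithmetic progression with at most $X$ terms and with difference prime to $q$. Burgess's bound states that, for $\psi\ne\chi_0$,
$$\sum_{n\in I}\psi(n)\ll_{k,\varepsilon}X^{1-1/k}q^{(k+1)/(4k^2)+\varepsilon}.\tag{2.6}$$
The case $k=1$ is the Pólya–Vinogradov inequality.

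In Section 5 we use the standard formalism of étale cohomology [D1], together with four results.

* (Deligne [D2].) The group $H^i_c$ of a sheaf of weight $0$ has weights at most $i$.
* (Artin.) If $X$ is affine and $\mathcal G$ is constructible, then $H^i(X,\mathcal G)=0$ for $i>\dim\operatorname{supp}\mathcal G$.
* (Katz [K, Theorem 12].) Take a tensor product of Kummer sheaves attached to $m$ affine forms in $n$ variables. Its compactly supported Betti numbers are $O_{m,n}(1)$.
* (Jacobi sums [D1, Sommes trig., §4].) Suppose that $\omega_1,\dots,\omega_m$ and their product are non-principal. Then the compactly supported cohomology of $\prod\omega_i(w_i)$ on $\sum w_i=-1$ is pure of weight $m-1$.

### 2.3. Expansion in $\mathrm{SL}_2(\mathbb F_q)$

**Proposition 2.2** (Bourgain–Gamburd [BG, Proposition 2]). *Let $0<\gamma\le\frac14$. There is $\delta>0$ such that the following holds for large $q$. Let $\nu$ be a symmetric probability measure on $\mathrm{SL}_2(\mathbb F_q)$ that gives mass less than $q^{-\gamma}$ to every coset of every proper subgroup. If $\|\nu\|>q^{-3/2+\gamma}$, then $\|\nu*\nu\|\le q^{-\delta}\|\nu\|$.*

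## 3. The Twisted Fourth Moment

For weights $u_1,\dots,u_4$ of lengths $N_1,\dots,N_4$, we put $\mathbf N=(N_1N_2N_3N_4)^{1/2}$ and
$$\Theta=\mathbb E_\chi\, D_{u_1}(\chi\chi_1)D_{u_2}(\chi\chi_2)\overline{D_{u_3}(\chi\chi_3)D_{u_4}(\chi\chi_4)}.\tag{3.1}$$
By orthogonality,
$$\Theta=\sum_{q\mid\det g}K(g)\,u_1(n_1)u_2(n_2)\overline{u_3(n_3)u_4(n_4)},$$
where
$$g=\begin{pmatrix}n_1&n_3\\ n_4&n_2\end{pmatrix},\qquad K(g)=\chi_1(n_1)\chi_2(n_2)\overline\chi_3(n_3)\overline\chi_4(n_4).\tag{3.2}$$
We write $\Theta=\Theta_D+\Theta_{OD}$, according as $\det g=0$ or $\det g\neq0$. Section 4 is devoted to the following estimate.

**Theorem 3.1.** *There is an absolute constant $\delta_0>0$ such that $\Theta_{OD}\ll\mathbf Nq^{-\delta_0}$ for all admissible quadruples and all dyadic weights with $Z\le q^{\delta_0}$ and $N_i\le q^{1+\delta_0}$.*

In the rest of this section we deduce Theorem 1.1. Both $\mathscr T$ and $\mathscr Z(1)$ are $O((qY)^C)$. Taking $A$ large, we may therefore assume that $Y$ is at most a sufficiently small power of $q$.

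### 3.1. Applying a Partition of Unity

Let $V_0$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Add to it a multiple of $x^{s_i}$ times a fixed bump function on $(\frac12,1)$, so as to obtain a function $V_i$ with
$$\int_0^\infty V_i(x)x^{-s_i}dx=0,\qquad V_i^{(j)}\ll_jY^j.$$
Let $X\asymp q^{1+\delta_0/2}$ be a power of $2$. Mellin inversion and a contour shift to the left give
$$L(\chi,s_i)=\sum_{n\geq1}\chi(n)n^{-s_i}V_i(n/X).$$
This holds for $\chi_0$ too, because the vanishing integral cancels the pole.

The function $W_i(x)=x^{-s_i}(V_i(x)-V_i(2x))$ is supported in $[\frac14,1]$ and has integral $0$. Telescoping, we find
$$\mathscr T=\overline\chi_1(\ell_1)\chi_3(\ell_2)\sum_{M_1,\dots,M_4\le X}M_1^{-s_1}M_2^{-s_2}M_3^{-\overline s_3}M_4^{-\overline s_4}\,\Theta.\tag{3.3}$$
The $M_i$ run over $1,2,4,\dots$, and $\Theta$ is formed with the dyadic weights
$$u_1(n)=1_{\ell_1\mid n}W_1\Big(\frac n{\ell_1M_1}\Big),\qquad u_3(n)=1_{\ell_2\mid n}W_3\Big(\frac n{\ell_2M_3}\Big),\qquad u_i(n)=W_i\Big(\frac n{M_i}\Big)\quad(i=2,4).$$
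By Theorem 3.1, the terms $\Theta_{OD}$ contribute $O(Yq^{-\delta_0+\varepsilon})$ to (3.3).

### 3.2. Computation of the Diagonal Part

**Lemma 3.2.** *For each $\kappa>0$ there is $\delta>0$ with the following property. Suppose that the quadruple is admissible, that $u_i$ is supported in $[N_i/4,N_i]$, and that $N=\max N_i\ge q^{1/2+\kappa}$. Then $\Theta_D\ll Z^C\mathbf NN^{-\delta}$.*

*Proof.* The positive solutions of $n_1n_2=n_3n_4$ are uniquely of the form
$$n_1=ab,\quad n_2=cd,\quad n_3=ac,\quad n_4=bd,\qquad (b,c)=1.$$
For such a solution,
$$K(g)=\chi_1\overline\chi_3(a)\,\chi_1\overline\chi_4(b)\,\chi_2\overline\chi_3(c)\,\chi_2\overline\chi_4(d),$$
and these four characters are non-principal.

Split $a,b,c,d$ into dyadic ranges. The product of the four sizes is $\asymp\mathbf N$, and one of the sizes is $\gg N^{1/2}\ge q^{1/4+\kappa/2}$. In the sum over that variable, remove the coprimality condition by Möbius inversion and split into classes modulo $R$. Partial summation and (2.6) then save a power of $N$. ∎

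By the lemma, we may extend the diagonal part of (3.3) to all powers of $2$, with an error $O(Y^Cq^{-\delta})$. To evaluate the completed series, insert a factor $(n_1n_2)^{-w}$ with $0<w\le1$. The series over the $n_i$ then converges absolutely, and its value is $(\ell_1\ell_2)^{-1/2-w}\mathscr Z(1+w)$. The lemma applies uniformly in $w$, so we may let $w\to0$ by dominated convergence. This proves Theorem 1.1, given Theorem 3.1.

## 4. The Off-Diagonal Term

Call a point $y\in[-\frac12,\frac12]^4$ *good* if there is $\eta>0$ such that $\Theta_{OD}\ll\mathbf Nq^{-\eta}$ for all admissible quadruples and all dyadic weights with
$$Z\le q^\eta,\qquad q^{1/2+y_i-\eta}\le N_i\le q^{1/2+y_i+\eta}.$$
A single $\eta$ serves for any compact set of good points. Thus Theorem 3.1 amounts to the statement that every point is good.

In each proof below, $\eta$ is chosen last, and $Z^Cq^\varepsilon$ is absorbed in $q^{O(\eta)}$. We use three remarks repeatedly.

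* Goodness is preserved by the permutations $1\leftrightarrow2$, $3\leftrightarrow4$ and $(1,2)\leftrightarrow(3,4)$.
* The sums $\Theta_D$ and $\Theta_{OD}$ do not change if all the $\chi_i$ are multiplied by one character.
* If some $y_i$ is positive, then by Lemma 3.2 it suffices to bound $\Theta$.

**Lemma 4.1.** *If $y_1+y_2+y_3+y_4<0$, then $y$ is good.*

*Proof.* The number of pairs of distinct positive integers $m\le N_1N_2$, $n\le N_3N_4$ that are congruent modulo $q$ is $O(\mathbf N^2/q)$. Hence $\Theta_{OD}\ll\mathbf N^2q^{-1+\varepsilon}$. ∎

### 4.1. The Off-Diagonal Term Using Expansion

**Proposition 4.2.** *For each $\kappa>0$ there is $\delta>0$ with the following property. For any $\chi_1,\chi_2$, any $\lambda\in\mathbb F_q^\times$, and any sequences $\alpha,\beta$ supported on $0<|m|\le q^{1-\kappa}$,*
$$\mathbb E_\chi\,\mathfrak g(\chi\chi_1)\mathfrak g(\chi\chi_2)\chi(\lambda)\sum_{m,n}\alpha_m\beta_n\overline\chi(mn)\ll q^{-\delta}\|\alpha\|\|\beta\|.$$

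*Proof.* Open the Gauss sums, with variables $x_1,x_2$. Orthogonality forces $\lambda x_1x_2=mn$, so we may write $x_1=mz$ and $x_2=n/(\lambda z)$. With $\psi=\overline\chi_1\chi_2$, the left side becomes
$$\overline\chi_2(\lambda)\sum_{z\ne0}\overline\psi(z)f_1(z)f_2\Big(\frac1{\lambda z}\Big),\tag{4.1}$$
where
$$f_1(z)=q^{-1/2}\sum_m\alpha_m\chi_1(m)e_q(mz),\qquad f_2(z)=q^{-1/2}\sum_n\beta_n\chi_2(n)e_q(nz).$$

Let $\pi$ be the unitary representation of $\mathrm{SL}_2(\mathbb F_q)$ on the functions $F:\mathbb F_q^2\setminus\{0\}\to\mathbb C$ with $F(tv)=\psi(t)F(v)$. The inner product is the sum over $\mathbb P^1(\mathbb F_q)$. Define
$$F_1(z,1)=f_1(z),\qquad F_2(1,z)=\overline{f_2(z/\lambda)},\qquad F_1(1,0)=F_2(0,1)=0.$$
The sum over $z$ in (4.1) is $\langle F_1,F_2\rangle$.

Let $H=\lfloor q^\kappa/20\rfloor$, and let $U_1,U_2$ be the lower and upper unipotent subgroups. By (2.4) we have $F_i=\pi(\mu_i)\tilde F_i$, where $\mu_i$ is the uniform measure on $H$ elements of $U_i$ and $\|\tilde F_i\|\le2\|F_i\|$. Invariant vectors exist only if $\psi=\chi_0$, and are then constant. Since $\alpha_0=0$, the vector $\tilde F_1$ is orthogonal to them. It therefore suffices to show that $\|\sigma(\nu)\|\ll q^{-\delta}$ for every non-trivial irreducible representation $\sigma$, where
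$$\nu=\check\mu_1*\mu_2*\check\mu_2*\mu_1,\qquad \check\mu(g)=\mu(g^{-1}).$$

Let $G_0$ be a proper subgroup. If $U_1\not\subset G_0$, then $U_1\cap G_0$ is trivial, and the last factor of $\nu$ gives $\nu(gG_0)\le1/H$. If $U_1\subset G_0$, then $U_2\cap G_0$ is trivial, because $U_1$ and $U_2$ generate the whole group. We may then drop the last factor, and $\check\mu_2$ gives the same bound. The bound passes to all convolution powers of $\nu$.

Apply Proposition 2.2 repeatedly with $\gamma=\min(\kappa/2,1/4)$. We get $\|\nu^{*k}\|\le q^{-5/4}$ for some $k\ll_\kappa1$. Since $\dim\sigma\ge(q-1)/2$, Plancherel's formula gives
$$\|\sigma(\nu)\|^{2k}\ll q^2\|\nu^{*k}\|^2\le q^{-1/2}.\qquad∎$$

**Corollary 4.3.** *The point $y$ is good in each of the following cases:*

(a) $\min(y_1+y_2,\,y_3+y_4)<0$;

(b) $y_1>y_3$ *and* $y_2>y_4$.

*Proof.* By Lemma 4.1 we may assume that $\sum y_i\ge0$. In case (a) we may also assume that $y_3+y_4<0$. In both cases we then have $y_1+y_2>0$.

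Apply (2.1) to $u_1$ and $u_2$ in (3.1). In case (a), group the variables into two products of lengths $N_1^*N_2^*$ and $N_3N_4$. In case (b), use the products of lengths $N_1^*N_3$ and $N_2^*N_4$. Proposition 4.2 applies with $\lambda=R^2$, and $\|\alpha\|\|\beta\|\ll\mathbf Nq^{O(\eta)}$. ∎

### 4.2. The Off-Diagonal Term Using the Trace Method

We need the following estimate, which is proved in Section 5. Indices are taken modulo $n$.

**Lemma 4.4.** *Let $n\ge4$ and $h\in\mathbb F_q^n$. Suppose that*
$$h_1+\dots+h_j\ne0\quad\text{and}\quad h_{j+1}+\dots+h_n\ne0\qquad(1\le j<n).\tag{4.2}$$
*Let $\rho_i,\omega_i,\rho_i'$ be non-principal characters such that each $\rho_i\omega_i\rho_i'$ is non-principal and $\omega_1\cdots\omega_n=\chi_0$. Then*
$$\sum_{z\in\mathbb F_q^n}\ \prod_{i=1}^n\rho_i(z_i+h_i)\,\omega_i(z_{i+1}-z_i-h_i)\,\rho_i'(z_{i+1})\ll_nq^{n/2}.$$

**Proposition 4.5.** *For an admissible quadruple, put*
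$$T(m,m')=\mathbb E_\chi\,\mathfrak g(\chi\chi_1)\mathfrak g(\chi\chi_2)\overline{\mathfrak g(\chi\chi_3)\mathfrak g(\chi\chi_4)}\,\overline\chi(m)\chi(m').$$
*For each $\kappa\in(0,1)$ there is $\delta>0$ such that $\langle T\beta,\alpha\rangle\ll q^{-\delta}\|\alpha\|\|\beta\|$ for all $\alpha,\beta$ supported on $0<|m|\le q^{1-\kappa}$.*

*Proof.* **Transforming the kernel.** Open the Gauss sums. Orthogonality forces $x_1x_2m'=x_3x_4m$. We parametrize the solutions by
$$x_1=mz,\qquad x_2=xz',\qquad x_3=m'z',\qquad x_4=xz.$$
The sum over $x$ is a Gauss sum, and we obtain
$$T(m,m')=\mathfrak g(\chi_2\overline\chi_4)\,\chi_1(m)\overline\chi_3(m')\,T'(m,m'),\qquad T'(m,m')=\frac1q\sum_{z,z'}e_q(mz-m'z')\mathcal K(z,z').$$
Here
$$\mathcal K(z,z')=q^{-1/2}\rho(z)\omega(z'-z)\rho'(z'),\qquad \rho=\chi_1\overline\chi_4,\quad\omega=\overline\chi_2\chi_4,\quad\rho'=\chi_2\overline\chi_3.$$
By admissibility, $\rho$, $\omega$, $\rho'$ and $\rho\omega\rho'=\chi_1\overline\chi_3$ are non-principal. Convolution by $q^{-1/2}\omega$ has norm $1$, so $\|\mathcal K\|\le1$.

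**Bounding a trace.** Let $H=\lfloor q^{\kappa/3}\rfloor$, $k=\lceil4/\kappa\rceil$ and $n=2k$. Let $P$ be the operator of multiplication by
$$\Big|\frac1H\sum_{h=1}^He_q(hm)\Big|^2=\sum_{|h|<H}p(h)e_q(hm).$$
Here $p$ is a symmetric probability measure with $p\le1/H$. Put $\mathcal A=P^{1/2}T'P^{1/2}$. Writing $S_h$ for translation by $h$, we have
$$\operatorname{tr}(\mathcal A\mathcal A^*)^k=\sum_{h_1,\dots,h_n}p(h_1)\cdots p(h_n)\operatorname{tr}\big(S_{h_1}\mathcal KS_{h_2}\mathcal K^*\cdots S_{h_n}\mathcal K^*\big).$$
Each trace on the right is at most $q$ in absolute value. If some cyclic rotation of $h$ satisfies (4.2), then the trace is $O_\kappa(1)$ by Lemma 4.4.

Suppose that no rotation does. View $h_1,\dots,h_n$ as the edges of an $n$-gon. Every vertex is then an endpoint of a proper arc on which the $h_i$ sum to zero. Joining the two endpoints of each such arc gives a graph without isolated vertices, which contains a forest with $k$ edges. The corresponding $k$ linear equations in $h$ are independent over $\mathbb F_q$, because the boundaries of the edges of a forest are independent.

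These $h$ therefore have total mass $O_\kappa(H^{-k})=O_\kappa(1/q)$. We conclude that
$$\operatorname{tr}(\mathcal A^*\mathcal A)^k\ll_\kappa1.\tag{4.3}$$

**Using dilations.** Let $\|\alpha\|=\|\beta\|=1$ and $\Lambda=|\langle T\beta,\alpha\rangle|$. For a prime $\ell\in[H,2H]$, let $\alpha^\ell,\beta^\ell$ be the dilates of $\alpha,\beta$ by $\ell$. They are supported on non-zero multiples of $\ell$ of size at most $q/(20H)$, where $P\ge\frac14$. Since $T(\ell m,\ell m')=T(m,m')$, we have $|\langle T\beta^\ell,\alpha^\ell\rangle|=\Lambda$.

The vectors $b_\ell=P^{-1/2}\overline\chi_3\beta^\ell$ thus satisfy $\|b_\ell\|\asymp1$ and $\|\mathcal Ab_\ell\|\gg\Lambda$. A non-zero integer of size less than $q$ has $O_\kappa(1)$ prime factors in $[H,2H]$. Hence $\sum_\ell|\langle v,b_\ell\rangle|^2\ll_\kappa\|v\|^2$ for all $v$. By Jensen's inequality and (4.3),
$$\frac{H}{\log H}\Lambda^{2k}\ll\sum_\ell\big\langle(\mathcal A^*\mathcal A)^kb_\ell,b_\ell\big\rangle\ll\operatorname{tr}(\mathcal A^*\mathcal A)^k\ll1.\qquad∎$$

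**Corollary 4.6.** *For each $\kappa\in(0,1)$ there is $\delta>0$ with the following property. Take an admissible quadruple and weights, not necessarily dyadic, with*
$$Z\le q^{\kappa/10},\qquad N_i\ge q^\kappa,\qquad N_1N_2,\ N_3N_4\ge q^{1+\kappa}.$$
*Then the characters $\chi\notin\{\overline\chi_1,\dots,\overline\chi_4\}$ contribute $O(Z^C\mathbf Nq^{-\delta})$ to (3.1). If the weights are dyadic, the same bound holds for $\Theta$. In particular, $y$ is good if $y_1+y_2>0$ and $y_3+y_4>0$.*

*Proof.* Apply (2.1) to all four weights, and group the dual variables as $(1,2)$ and $(3,4)$. The factors $\chi(R)$ cancel, and we get sequences $\alpha,\beta$ of length at most $q^{1-\kappa/2}$.

For dyadic weights this step is valid for every $\chi$, so Proposition 4.5 applies directly. For general weights, restoring the omitted characters in the dual expression costs $O(q^{-\kappa/2}\|\alpha\|\|\beta\|)$, and then Proposition 4.5 applies again. ∎

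### 4.3. The Off-Diagonal Term Using Hecke Operators

Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Let $M(n)$ be the set of integer matrices with determinant $n$ and coprime entries. For $g\in M(q)$, let $x_g\in\mathbb P^1(\mathbb F_q)$ be the line spanned by the rows of $g$ modulo $q$. This identifies $\Gamma\backslash M(q)$ with $\mathbb P^1(\mathbb F_q)$, and we choose representatives $g_x$.

A *test function* of complexity $Z$ is a function on integer matrices of the form
$$\Phi(g)=\varpi(g)W(g/\sqrt q).$$
Here $\varpi$ and $W$ are bounded, and $\varpi$ has a period $R\le Z$. The function $W$ is $O(Z)$-Lipschitz and is supported on matrices with entries at most $Z$.

Two matrices in $M(q)$ with entries $O(Z\sqrt q)$ and the same row line differ by an element of $\Gamma$ with entries $O(Z^2)$. The same is true for column lines. So each line carries $O(Z^C)$ such matrices. The next two results are therefore trivial unless $Z$ is at most a small power of $q$, which we assume in their proofs.

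#### 4.3.1. Twisted Hecke orbits

Let $p_1,\dots,p_4$ be non-zero integer column vectors with entries at most $Z$. Let $\psi_1,\dots,\psi_4$ be characters with product $\chi_0$. Then
$$F(x)=\prod_{i=1}^4\psi_i(x\cdot p_i)\tag{4.4}$$
is a function on $\mathbb P^1(\mathbb F_q)$. We say that $F$ is *ramified* at a direction if the product of the $\psi_i$ with $p_i$ in that direction is non-principal.

**Lemma 4.7.** *If $F$ is ramified at some direction and $\Phi$ has complexity $Z$, then*
$$\sum_{g\in M(q)}F(x_g)\Phi(g)\ll Z^Cq^{1-1/65}.$$

*Proof.* **Smoothing.** Let $G=\mathrm{SL}_2(\mathbb R)\times\mathrm{GL}_2(\mathbb Z/R\mathbb Z)$, with $\Gamma$ embedded diagonally and with counting measure on the finite factor. For $m\in M(n)$ with $(n,R)=1$, put
$$\tilde m=(m/\sqrt n,\ m\bmod R)\in G.$$
For a function $F'$ on $\mathbb P^1(\mathbb F_q)$, define the left $\Gamma$-invariant measure
$$\mu_{F'}=\frac1q\sum_{g\in M(q)}F'(x_g)\delta_{\tilde g}.$$
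Let $\vartheta$ be the normalized indicator function of the ball of radius $q^{-1/64}$ about the identity. Thus $B=\sup\vartheta\ll q^{3/64}$. Put $\varphi=\mu_F*\vartheta*\vartheta$. Viewing $\Phi$ as a function on $G$, we have
$$\frac1q\sum_{g\in M(q)}F(x_g)\Phi(g)=\int_G\Phi\varphi+O(Z^Cq^{-1/64})\ll Z^C\big(\|\varphi\|+q^{-1/64}\big).\tag{4.5}$$
In this proof, norms of functions on $G$ are taken in $L^2(\Gamma\backslash G)$.

**The Hecke relation.** Let $L=q^{1/8}$. Let $\ell$ run over the primes in $[L,2L]$, and let $n$ run over these primes and their squares. Put
$$T_n\varphi=n^{-1/2}\sum_{m\in M(n)/\Gamma}\delta_{\tilde m}*\varphi.$$
Let $S_\ell$ be translation by the central element $(1,\ell)$, which is unitary. Then $T_\ell^2=T_{\ell^2}+(1+\ell^{-1})S_\ell$ and $T_\ell^*=S_\ell^{-1}T_\ell$. Hence $\|\varphi\|^2\le\|T_\ell\varphi\|^2+\|T_{\ell^2}\varphi\|\|\varphi\|$, and so
$$\frac L{\log L}\|\varphi\|^2\ll\sum_n\|T_n\varphi\|^2.\tag{4.6}$$

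A matrix in $M(nq)$ factors in either order into elements of $M(n)$ and $M(q)$, uniquely up to $\Gamma$. Also $x_{mg}=x_g$ and $x_{gm}=x_gm$. With $F_m(x)=F(xm)$, it follows that
$$T_n\varphi=n^{-1/2}\sum_{m\in\Gamma\backslash M(n)}\int_G\vartheta(\tilde m^{-1}u)\,\big(\mu_{F_m}*\delta_u*\vartheta\big)\,du.\tag{4.7}$$

**Heights.** For $u\in G$, let $|u|$ be the norm of its real component $u_\infty$. Let $\operatorname{ht}(u)\gg1$ be the inverse square of the length of a shortest non-zero vector of $\mathbb Z^2u_\infty$.

In (4.7), choose the representatives $m$ so that their rows form a reduced basis, with the longer row first. Then $|\tilde m|^2\asymp\operatorname{ht}(\tilde m)\le n$. The integrals are supported in a set
$$\mathfrak S=\{\operatorname{diag}(a,a^{-1}):1\le a\le 2L\}\,\Omega\times\mathrm{GL}_2(\mathbb Z/R\mathbb Z),$$
where $\Omega$ is a fixed compact set. The measure of $\mathfrak S$ is $O(Z^4\log q)$.

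Let $u\in\mathfrak S$ and $t>1$. If $\operatorname{ht}(\tilde g_xu)\ge t$, there is a primitive $v\in\mathbb Z^2$ that reduces to $x$ and satisfies $|vu_\infty|^2\le q/t$. A unimodular lattice has $O(1+r^2)$ primitive vectors of length at most $r$. So there are $O(1+q/t)$ such $x$. As all these heights are $O(q|u|^2)$, we get
$$\sum_x\operatorname{ht}(\tilde g_xu)\ll q|u|^2\log q,\qquad\sum_x\operatorname{ht}(\tilde g_xu)^{1/2}\ll q.\tag{4.8}$$
Similarly, if $\operatorname{ht}(\tilde m)\geq t$, then the row lattice of $m$ is $\mathbb Zv+n\mathbb Z^2$ for a primitive $v$ with $|v|^2\le n/t$. This gives
$$\sum_{m\in\Gamma\backslash M(n)}|\tilde m|^2\ll n\log q.\tag{4.9}$$

The function $\vartheta_u=\sum_{\gamma\in\Gamma}\delta_{\gamma u}*\vartheta$ has integral $1$ over $\Gamma\backslash G$ and is $O(B\operatorname{ht}(u))$ pointwise. Therefore
$$\mu_{F_m}*\delta_u*\vartheta=\frac1q\sum_xF_m(x)\vartheta_{\tilde g_xu},\qquad\|\vartheta_{\tilde g_xu}\|^2\ll B\operatorname{ht}(\tilde g_xu).\tag{4.10}$$

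**Almost orthogonality.** Since $\prod\psi_i=\chi_0$, the function $F$ is ramified at two directions at least. Represent two of them by primitive vectors $p,p'$, and put $\Delta=|\det(p,p')|<L$. Call $m\in M(n)$ *regular* if $n$ divides neither $mp$ nor $mp'$.

At most two cosets in $\Gamma\backslash M(n)$ are irregular. By (4.10) and the second bound in (4.8), their contribution to (4.7) has norm $O((B/n)^{1/2})$.

Let $m$ be regular. The prime $\ell$ cannot divide both $mp$ and $mp'$, because $\ell\nmid\Delta$. So the primitive vectors in the directions of $mp$ and $mp'$ have determinant $\pm\Delta\ell$ or $\pm\Delta\ell^2$. These two directions therefore determine $\ell$, and then determine $m$ up to $O(1)$ choices.

The vectors $mp_i$ have entries $O(ZL^2)$, so two of them are proportional modulo $q$ only if they are proportional over $\mathbb Q$. By Weil's bound, $\sum_xF_m(x)\overline{F_{m'}(x)}\ll\sqrt q$ unless $F_m$ and $F_{m'}$ are ramified at the same directions. For a given $m$, this exception occurs for $O(1)$ regular $m'$, counting all $n$ together.

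There are $O(L^3)=O(\sqrt q)$ representatives in all. The Gram matrix of the regular $F_m$ thus has norm $O(q)$. By (4.8) and (4.10), for $u\in\mathfrak S$,
$$\sum_n\sum_{m\text{ regular}}\|\mu_{F_m}*\delta_u*\vartheta\|^2\ll\frac1q\sum_x\|\vartheta_{\tilde g_xu}\|^2\ll B|u|^2\log q.$$

**Conclusion.** Apply the Cauchy–Schwarz inequality to the regular part of (4.7), with the weight $|u|^2$, and use (4.9). This gives
$$\sum_n\|T_n\varphi\|^2\ll B+B\log q\int_{\mathfrak S}|u|^{-2}\sum_n\sum_{m\text{ regular}}\|\mu_{F_m}*\delta_u*\vartheta\|^2du\ll Z^4B^2\log^3q.$$
By (4.6), $\|\varphi\|\ll Z^2q^{-1/64}\log^2q$. The lemma follows from (4.5). ∎

#### 4.3.2. The twisted determinant equation

**Proposition 4.8.** *There is an absolute constant $\delta>0$ such that, for every admissible quadruple and every test function of complexity $Z$,*
$$\sum_{q\mid\det g,\ \det g\ne0}K(g)\Phi(g)\ll Z^Cq^{1-\delta}.$$
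*In particular, $y=0$ is good.*

*Proof.* The determinant is $hq$ with $0<|h|\le2Z^2$. Such a matrix is uniquely a product $gm_0$, where $g\in M(q)$ and $m_0$ has determinant $h$ and is in Hermite normal form. It suffices to fix $m_0$ and bound
$$S=\sum_{g\in M(q)}K(gm_0)\Phi(gm_0).$$
Write $S=\sum_wS(w)$, where $w\in\mathbb P^1(\mathbb F_q)$ is the line spanned by the columns of $g$ modulo $q$.

Let $L$ be a small power of $q$. Replace $w$ by $\operatorname{diag}(\ell,1)w$, average over the primes $\ell\in[L,2L]$, and apply the Cauchy–Schwarz inequality. Since $S(w)\ll Z^C$, we get
$$|S|^2\ll Z^Cq^2\frac{\log L}L+q\max_t\Big|\sum_wS(tw)\overline{S(w)}\Big|.\tag{4.11}$$
The maximum is over $t=\operatorname{diag}(\ell,\ell')$ with distinct primes $\ell,\ell'\in[L,2L]$.

The last sum runs over pairs $g,g'\in M(q)$ such that $tg$ and $g'$ have the same column line. Equivalently, $tg=g'm$ for an integer matrix $m$ of determinant $\ell\ell'$. The entries of $m$ are $O(Z^CL)$. We fix $m$ and sum over $g$.

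For a column $u$ and a row $v$ over $\mathbb F_q$, we have $K(uv)=K_1(u)K_2(v)$, where
$$K_1(u)=\chi_1\overline\chi_3(u_1)\,\chi_2\overline\chi_4(u_2),\qquad K_2(v)=\chi_1\overline\chi_4(v_1)\,\chi_2\overline\chi_3(v_2).$$
Write $g\equiv uv$, so that $g'\equiv(tu)(vm^{-1})$. The entries of $g$ are smaller than $q$, so no row of $g$ vanishes modulo $q$. Hence $K_1(tu)\overline{K_1(u)}$ is a constant depending only on $t$. Up to a constant of modulus $1$, we obtain
$$K(g'm_0)\overline{K(gm_0)}=K_2\big(v\operatorname{adj}(m)m_0\big)\overline{K_2(vm_0)}=F(x_g).$$
The function $F$ has the form (4.4), with four non-principal characters.

Suppose first that $m$ does not permute the directions of the two columns of $m_0$. Then some direction occurs exactly once in $F$, so $F$ is ramified. The remaining factors, including the condition that $tgm^{-1}$ be integral, form a test function of complexity $(ZL)^C$. By Lemma 4.7, all such $m$ together contribute $O((ZL)^Cq^{1-1/65})$.

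Otherwise $h\,m_0^{-1}mm_0$ is an integral diagonal or antidiagonal matrix of determinant $h^2\ell\ell'$. There are $O(Z^C)$ such $m$. For each of them, the second row $r$ of $g$ satisfies $r\operatorname{adj}(m)\equiv0\pmod\ell$, and so lies in a lattice of index $\ell$.

Let $X=Z^C\sqrt q$ be a bound for the entries of $g$. The row $r$ is primitive, so it determines the first row up to adding multiples of $r$. This leaves $O(X/|r|)$ choices. Summing over $r$ gives
$$O(X^2/\ell+X\ell)=O(Z^Cq/L)$$
matrices $g$.

Inserting both estimates in (4.11), we find
$$|S|^2\ll q^2\big(Z^CL^{-1}\log L+(ZL)^Cq^{-1/65}\big).$$
Taking for $L$ a sufficiently small power of $q$ completes the proof. ∎

### 4.4. The Off-Diagonal Term Using Differencing

Throughout this subsection we normalize $\chi_1=\chi_0$. Then $\chi_4$ and $\psi=\chi_2\overline\chi_4$ are non-principal. Sorting the terms of $\Theta$ by $x\equiv n_1/n_3\equiv n_4/n_2$ gives $\Theta=\sum_{x\in\mathbb F_q}f(x)r(x)$, where
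$$f(x)=\sum_b\overline{\chi_3(b)u_3(b)}\,U_1(bx),\qquad r(x)=\sum_{c\equiv xd\ (\mathrm{mod}\ q)}\chi_2(d)u_2(d)\overline{\chi_4(c)u_4(c)}.$$

Assume that $y_1>y_3$. Fix $0<\kappa<y_1-y_3$ and put $J=\lfloor q^\kappa\rfloor$. By (2.2), the function $x\mapsto f(-Rx)$ has frequencies of size at most $N_1^*N_3\le q/(20J)$, and $\|f\|^2\ll q^{O(\eta)}N_1N_3$. By (2.4) and the Cauchy–Schwarz inequality,
$$\Big|\sum_xf(x)r(x)\Big|^2\ll q^{O(\eta)}N_1N_3\,V(r),\qquad V(r)=\sum_x\Big|\frac1J\sum_{j\le J}r(x+Rj)\Big|^2.\tag{4.12}$$
The same inequality holds for any subsum of $r$. Our aim is to show that $V\ll N_2N_4q^{-\delta}$, with $\delta$ independent of $\eta$.

**Lemma 4.9.** *The point $y$ is good if*
$$y_1>y_3,\qquad y_4>y_2,\qquad-\tfrac12<y_2+y_4\le0,\qquad\min(y_1+y_2,\,y_3+y_4)\le0.$$

*Proof.* We may assume that $\sum y_i\ge0$, so that $y_1>0$. Let $\kappa=\frac12\min(y_1-y_3,\,y_4-y_2)$ and $k=\lceil1/\kappa\rceil$. Let $E=q^\theta$, where $\theta>0$ is small in terms of $y$.

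We first remove the terms with $(c,d)>E$. By Möbius inversion,
$$1_{(c,d)>E}=\sum_{e\mid(c,d),\ e>E}\lambda_e,\qquad|\lambda_e|\le\tau(e).$$
The term $e$ contributes $\lambda_e\psi(e)$ times a sum $\Theta$ with the dyadic weights $u_1$, $u_2(e\,\cdot)$, $u_3$, $u_4(e\,\cdot)$. The exponents of their lengths lie within $O(\eta)$ of the compact set
$$\{y':\min(y_1'+y_2',\,y_3'+y_4')\le-\theta/2\}.$$
By Corollary 4.3(a) and Lemma 3.2, this sum is $O(\mathbf Ne^{-1}q^{-\delta})$. The total over $e$ is acceptable.

Let $r_E$ be the part of $r$ with $(c,d)\le E$. The substitution $c\mapsto c+Rjd$ preserves $(c,d)$, so
$$r_E(x+Rj)=\overline\chi_4(x+Rj)\sum_{c\equiv xd,\ (c,d)\le E}\psi(d)u_2(d)\overline{u_4(c+Rjd)}.$$
Here $u_4(c+Rjd)=u_4(c)+O(q^{-\kappa/2})$. Let $\nu(x)$ count the pairs in this sum with $|c|\le2N_4$ and $0<d\le N_2$. Put $S(x)=J^{-1}\sum_{j\le J}\overline\chi_4(x+Rj)$. Then
$$V(r_E)\ll\sum_x\nu(x)^2\big(|S(x)|^2+q^{-\kappa}\big).$$

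The pairs counted by $\nu(x)$ lie in a lattice of covolume $q$. If they span the plane, there are $O(N_2N_4/q)$ of them. If not, they are multiples of one vector, and there are at most $E$. Hence $\nu(x)\ll E$. Also $\sum_x\nu(x)\ll N_2N_4$. Hölder's inequality and (2.5) now give
$$V(r_E)\ll EN_2N_4\bigg(\Big(\frac{E\sqrt q}{N_2N_4}\Big)^{1/k}+q^{-\kappa}\bigg).$$
Since $y_2+y_4>-\frac12$, this saves a power of $q$ when $\theta$ is small. ∎

**Lemma 4.10.** *The point $y$ is good if $y_1>y_3$ and $y_2=y_4\ge0$.*

*Proof.* We may assume that $\sum y_i\ge0$, so that some $y_i$ is positive. Put $v=y_2$ and $N=q^{1/2+v}$. We take $\kappa$ small in terms of $y$, and write $Q$ for quantities of size $O((Jq^\eta)^C)$. Expanding the square in (4.12) gives
$$V(r)\ll\frac1J\sum_{|j|<RJ,\ R\mid j}|\mathcal C(j)|,\qquad\mathcal C(j)=\sum_xr(x)\overline{r(x+j)}.$$
By Parseval's identity and (2.3),
$$\mathcal C(0)=\mathbb E_\chi|D_{u_2}(\chi\chi_2)D_{u_4}(\chi\chi_4)|^2\ll N^2q^{O(\eta)}.$$

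Let $j\ne0$. The sum $\mathcal C(j)$ runs over $c,d,c',d'$ with $c'/d'\equiv c/d+j$. Put
$$g=\begin{pmatrix}c&c+jd\\ c'-jd'&c'\end{pmatrix},\qquad\Phi_j(g)=u_2(d)\overline{u_4(c)u_2(d')}\,u_4(c').$$
We set $\Phi_j=0$ on matrices that are not of this form. Since
$$\det g=j(cd'-c'd+jdd'),$$
the congruence says that $q\mid\det g$. It also gives $d/d'\equiv(c+jd)/c'$. The product of the characters in $\mathcal C(j)$ is therefore $K'(g)$, the function (3.2) attached to the quadruple
$$(\overline\chi_4,\ \overline\psi,\ \overline\chi_2,\ \chi_0).$$
This quadruple is admissible, because $\chi_4$ and $\psi$ are non-principal. Hence
$$\mathcal C(j)=\sum_{q\mid\det g}K'(g)\Phi_j(g)-|U_2(0)D_{u_4}(\overline\psi)|^2.\tag{4.13}$$
The last term removes the matrices with $d\equiv d'\equiv0$. It vanishes if $v=0$, and it is $O(q^{1+O(\eta)})$ in all cases by the Pólya–Vinogradov inequality.

**The case $v=0$.** Here $\Phi_j$ is a test function of complexity $Q$. By Proposition 4.8, the non-singular matrices contribute $O(Qq^{1-\delta})$ to (4.13).

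If $\det g=0$, then $c'/d'=c/d+j$ in $\mathbb Q$, which forces $|j|\le q^{O(\eta)}$. The two fractions have the same reduced denominator, so each pair $c,d$ leaves $O((c,d))$ choices for $c',d'$. There are thus $O(q^{1+O(\eta)})$ singular matrices for each such $j$. We get
$$V(r)\ll q^{1+O(\eta)}J^{-1}+Qq^{1-\delta},$$
which suffices when $\kappa$ is small.

**The case $v>0$.** Split the entries of $g$ into classes modulo $|j|R$, and expand the smooth part of $\Phi_j$ in a Fourier series. This expresses $\Phi_j$ as a linear combination, with coefficients of total size $Q$, of products of four weights. These weights have complexity $Q$ and length $2(1+|j|)\max(N_2,N_4)$.

Detect the congruence in (4.13) by characters $\chi$, as in (3.1). By Corollary 4.6, all but at most four characters together contribute $O(QN^2q^{-\delta})$, with $\delta$ depending only on $v$.

For each remaining character, the sum over $g$ factors over the two rows. Up to complex conjugation, each factor has the form
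$$\Sigma=\sum_{c,d}\overline{u_4(c)}u_2(d)\,\xi(c)\xi'(c\pm jd),\qquad\xi\xi'=\psi.$$
We claim that
$$\Sigma\ll q^{O(\eta)}\frac{N\sqrt q}{|j|}+Qq.\tag{4.14}$$

If $\xi$ and $\xi'$ are both non-principal, we separate the variables as above. Two applications of the Pólya–Vinogradov inequality give $\Sigma\ll Qq$.

Otherwise exactly one of them is principal. We may replace it by the constant $1$, with an error $O(q^{1+O(\eta)})$. If it is $\xi'$, then the sum over $d$ is negligible by (2.2). If it is $\xi$, we are left with
$$\sum_e\psi(e)\sum_d\overline{u_4(e\mp jd)}\,u_2(d).$$
By Poisson summation in $d$, the inner sum is a bounded function of $e\bmod R$ times
$$\frac1{|j|}\int\overline{W_4\Big(\frac x{N_4}\Big)}\,W_2\Big(\pm\frac{e-x}{jN_2}\Big)dx.$$
This function of $e$ has total variation $O(ZN_4/|j|)$. The Pólya–Vinogradov inequality gives (4.14).

Each remaining character enters the average with weight $1/(q-1)$. Thus
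$$\mathcal C(j)\ll q^{O(\eta)}N^2j^{-2}+Q(N^2q^{-\delta}+q),$$
and consequently
$$V(r)\ll N^2\big(q^{O(\eta)}J^{-1}+Qq^{-\delta}+Qq^{-2v}\big).$$
This suffices when $\kappa$ is small. ∎

**Lemma 4.11.** *The point $(\frac12,-\frac12,0,0)$ is good.*

*Proof.* Write $n_1n_2-n_3n_4=hq$. Both $n_2$ and $|h|$ are at most $q^{O(\eta)}$. Fix $h,n_2,n_3$ and the class of $n_4$ modulo $Rn_2$. Since $\chi_1=\chi_0$, we are left with a sum of $\overline\chi_4(n_4)$ against a function of total variation $O(Z)$. By (2.6) with $k=2$, this sum is $O(q^{7/16+O(\eta)})$. Hence $\Theta_{OD}\ll q^{15/16+O(\eta)}$, whereas $\mathbf N=q^{1+O(\eta)}$. ∎

### 4.5. Combining the Estimates

We now show that every point $y$ is good. By symmetry, assume that $y_1+y_2\ge y_3+y_4$. If $y_3+y_4<0$, we use Corollary 4.3(a). If $y_3+y_4>0$, we use Corollary 4.6.

So let $y_3+y_4=0$. By symmetry again, we may assume that
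$$y_3=v,\qquad y_4=-v,\qquad v\ge0,\qquad y_1\ge|y_2|.$$
If $y_1>v$ and $y_2>-v$, then Corollary 4.3(b) applies. We may therefore assume that
$$y_1+y_4\le0\qquad\text{or}\qquad y_2+y_3\le0.\tag{4.15}$$
Either alternative implies $y_2\le y_3$. We also have $y_1\ge y_4$. There are three cases.

1. If $y_1=y_4$, then $y=0$, and Proposition 4.8 applies.
2. If $y_1>y_4$ and $y_2=y_3$, then Lemma 4.10 applies to $(y_1,y_2,y_4,y_3)$.
3. Suppose that $y_1>y_4$ and $y_3>y_2$. Both sums in (4.15) are at least $-\frac12$.
   * If $-\frac12<y_2+y_3\le0$, then Lemma 4.9 applies to $(y_1,y_2,y_4,y_3)$.
   * If $-\frac12<y_1+y_4\le0$, then Lemma 4.9 applies to $(y_3,y_4,y_2,y_1)$.
   * If one of the sums equals $-\frac12$, then $y$ is $(\frac12,-\frac12,0,0)$ or $(0,0,\frac12,-\frac12)$, and Lemma 4.11 applies.

This proves Theorem 3.1, subject to Lemma 4.4.

## 5. A Complete Character Sum

We prove Lemma 4.4. The use of Artin's theorem on a partial compactification is familiar from the theory of hyperplane arrangements; see [CDO]. Hypothesis (4.2) controls only two of our hyperplanes, so we combine that method with an estimate for the dimensions of supports.

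Put
$$s_i=z_i+h_i,\qquad t_i=z_{i+1},\qquad w_i=t_i-s_i,$$
and abbreviate $s=s_n$ and $t=t_n=z_1$. Let $\mathcal L$ be the tensor product of the Kummer sheaves $\rho_i(s_i)$, $\omega_i(w_i)$ and $\rho_i'(t_i)$. It is lisse on the complement of the $3n$ hyperplanes, and we extend it by zero to $X=(\mathbb P^1)^n$. Cohomology is taken over $\overline{\mathbb F}_q$.

By the trace formula and the theorems of Deligne and Katz, it suffices to show that $H^i(X,\mathcal L)$ has weights at most $n$ for $i>n$. Let $D=\{s=0\}\cup\{t=0\}\subset X$. Let $j$ be the inclusion of $X\setminus D$, and put $\mathcal Q=(Rj_*j^*\mathcal L)|_D$. Since $\mathcal L$ vanishes on $D$, there is an exact sequence
$$H^{i-1}(D,\mathcal Q)\longrightarrow H^i(X,\mathcal L)\longrightarrow H^i(X\setminus D,\mathcal L).\tag{5.1}$$

### 5.1. The Complement of $D$

We show that the last group in (5.1) vanishes for $i>n$.

For $2\le m\le n$, take the factors of $\mathcal L$ with indices $1,\dots,m-1$. Push their product forward, with compact supports, to the affine plane with coordinates $(z_1,z_m)$. Call the resulting complex $\mathcal M_m$. We claim that
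$$\dim\operatorname{supp}\mathcal H^i(\mathcal M_m)\le m-i,\tag{5.2}$$
where a negative bound means that the support is empty.

This is clear for $m=2$. To pass from $m$ to $m+1$, we tensor with sheaves, which does not enlarge supports, and we integrate over $z_m$ against $\omega_m(z_{m+1}-z_m-h_m)$.

Let $\mathcal G$ be a sheaf on the $(z_1,z_m)$-plane whose support has dimension $d$. It suffices to show that its $a$-th direct image under this integration has support of dimension at most $d+1-a$, for $a=0,1,2$.

* For $a=0$ this is clear.
* For $a=1,2$, a non-zero stalk requires the restriction of $\mathcal G$ to the line $z_1=\text{const}$ to have infinite support. Such $z_1$ form a set of dimension at most $d-1$. This settles $a=1$.
* For $a=2$, the restriction must also fail to be lisse at $z_m=z_{m+1}-h_m$. Otherwise inertia at this point acts through $\omega_m\ne\chi_0$, and there are no coinvariants. This leaves finitely many $z_{m+1}$ for each $z_1$.

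So (5.2) holds.

The projection of $X\setminus D$ to the coordinates $(z_1,z_n)$ is proper. Its image $(\mathbb P^1\setminus\{0\})\times(\mathbb P^1\setminus\{-h_n\})$ is affine. The direct image of $\mathcal L$ is $\mathcal M_n$ tensored with the factors of index $n$ and extended by zero. By (5.2) and Artin's theorem, $H^i(X\setminus D,\mathcal L)=0$ for $i>n$.

### 5.2. The Contribution of $D$

Let $P$ be a geometric point of $D$. Join the indices $i$ and $i+1$ by an edge if $z_i$ and $z_{i+1}$ are finite at $P$ and $w_i(P)=0$. Let $I$ be the connected component of $1$ if $t(P)=0$, and of $n$ if $s(P)=0$. These agree when both vanish.

Consider the forms $z_i$ and $z_i+h_i$ with $i\in I$, other than $s$ and $t$. Following the edges shows that each of their values at $P$ is, up to sign, one of the sums in (4.2). These forms are therefore units near $P$. There are three cases.

**(i) Only one of $s,t$ vanishes at $P$, say $t$.** Take as coordinates $t$, the $w_i$ along the edges of $I$, and the $z_i$ with $i\notin I$. Near $P$, each of our forms other than $t$ is a unit times a function of the remaining coordinates. This includes a form $w_i$ that links $I$ to an infinite coordinate, since it is a unit times that coordinate.

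Up to a lisse twist, $\mathcal L$ is thus locally the external product of $\rho_n'(t)$ with another sheaf. Since $\rho_n'\ne\chi_0$, the Künneth formula gives $\mathcal Q_P=0$.

**(ii) Both vanish at $P$, and not all $n$ edges are present.** Take as coordinates $s$, $t$, the $w_i$ with $i\ne n$ along the edges of $I$, and the $z_i$ with $i\notin I$. The same argument reduces us to the sheaf $\rho_n(s)\omega_n(t-s)\rho_n'(t)$ at the origin of the $(s,t)$-plane.

Blow up the origin. Locally along the exceptional curve, the sheaf is an external product whose normal factor is the Kummer sheaf of $\rho_n\omega_n\rho_n'\ne\chi_0$. The Künneth formula and proper base change give $\mathcal Q_P=0$.

**(iii) Both vanish at $P$, and all $n$ edges are present.** There is at most one such point, and it is defined over $\mathbb F_q$. Near it, up to a lisse twist of weight $0$, the sheaf $\mathcal L$ is
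$$\mathcal L_0=\rho_n(s)\rho_n'(t)\prod_{i=1}^n\omega_i(w_i),\qquad w_1+\dots+w_n=0,\qquad t=s+w_n.$$
This sheaf lives on the affine space with coordinates $s,w_1,\dots,w_{n-1}$, with $P$ at the origin.

Blow up the origin, and let $E\cong\mathbb P^{n-1}$ be the exceptional divisor. The monodromy around $E$ is $\rho_n\rho_n'$, since $\prod\omega_i=\chi_0$. If $\rho_n\rho_n'\ne\chi_0$, then $\mathcal Q_P=0$ as before.

Otherwise $\mathcal L_0$ descends to a sheaf $\mathcal L_E$ on $E$. The arguments of (i) and (ii) apply to $\mathcal L_0$ away from the origin. They show that $\mathcal L_E$ is the derived direct image of its restriction to $\{st\ne0\}$. So on the blow-up, the direct image from the complement of $D$ restricts to $E$ with cohomology sheaves $\mathcal L_E$ and $\mathcal L_E(-1)$. Hence the weights of $\mathcal Q_P$ exceed those of $H^*(E,\mathcal L_E)$ by at most $2$.

The sheaf $\mathcal L_E$ vanishes on $w_n=0$, so $H^*(E,\mathcal L_E)$ is the compactly supported cohomology of the chart $w_n=1$. On this chart, $\mathcal L_E$ is the external product of
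$$\rho_n\Big(\frac s{s+1}\Big)\ \text{ on }\mathbb A^1\qquad\text{and}\qquad\prod_{i<n}\omega_i(w_i)\ \text{ on }\ \sum_{i<n}w_i=-1.$$
In the variable $s/(s+1)$, the first factor is a non-trivial Kummer sheaf on $\mathbb G_m\setminus\{1\}$. Its compactly supported cohomology has weight $0$. The second factor gives a Jacobi sum with $\prod_{i<n}\omega_i=\overline\omega_n\ne\chi_0$, and has weight $n-2$. So $\mathcal Q_P$ has weights at most $n$.

We have shown that $\mathcal Q$ is supported on at most one point, where its weights are at most $n$. By (5.1) and §5.1, the group $H^i(X,\mathcal L)$ has weights at most $n$ for $i>n$. This proves Lemma 4.4, and completes the proof of Theorem 1.1. ∎

## 6. Simultaneous Non-Vanishing

We prove Theorem 1.2. Write
$$\Pi(\chi)=\prod_{i=1}^4|L(\chi\chi_i,\tfrac12)|.$$
We first show that
$$\mathbb E_\chi\,\Pi(\chi)\gg_\varepsilon q^{-\varepsilon/10}.\tag{6.1}$$

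Suppose that no three of the $\chi_i$ coincide. Then we can order them to form an admissible quadruple. For $\psi\ne\chi_0$ we have $|L(\psi,1)|\gg_\varepsilon q^{-\varepsilon}$, by Siegel's theorem if $\psi$ is real and by the classical zero-free region otherwise. Also $|L(\psi,2)|\le\zeta(2)$ for every $\psi$. So (6.1) follows from (1.1).

If three of the characters coincide, we may translate $\chi$ and assume that $\Pi(\chi)=X^3X'$, where $X=|L(\chi,\frac12)|$ and $X'=|L(\chi\psi,\frac12)|$ for some $\psi$. The quantity $\mathbb E_\chi X^2X'^2$ is $\gg q^{-\varepsilon}$ for every $\varepsilon>0$. This is the previous case if $\psi\ne\chi_0$, and it follows from [Y] if $\psi=\chi_0$. By [Y] we also have $\mathbb E_\chi X'^4\ll\log^4q$. Hölder's inequality gives
$$\mathbb E_\chi X^2X'^2\le\big(\mathbb E_\chi X^3X'\big)^{2/3}\big(\mathbb E_\chi X'^4\big)^{1/3},$$
and (6.1) follows again.

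For large $q$, the characters with $\Pi(\chi)<q^{-\varepsilon}$ account for less than half of the average in (6.1). The Weyl bound $L(\chi,\frac12)\ll_\varepsilon q^{1/6+\varepsilon}$ of Petrow and Young [PY] gives $\Pi(\chi)\ll q^{2/3+\varepsilon/10}$ for all $\chi$. The number of characters with $\Pi(\chi)\ge q^{-\varepsilon}$ is therefore $\gg_\varepsilon q^{1/3-\varepsilon/5}$. ∎

Under the Lindelöf hypothesis, the same argument gives $q^{1-\varepsilon}$ such characters.
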